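\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Sy}{\mathcal S}
\newcommand{\fl}{\mathfrak f}
\newcommand{\sw}{\mathsf w}

\begin{document}
\title[Failure of radial scattering]{Failure of radial scattering for the vector-valued subcritical wave equation with inverse square potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing energy subcritical wave equation with a pure power nonlinearity and an inverse square potential, which may be zero, for a field with at least $28$ real components. In dimensions $3\le d\le 6$, for every non-cubic power from the conformal one up to the energy critical one, we construct radial solutions of arbitrarily small energy that do not scatter. Almost all of their energy falls behind every light cone. Neither a force nor a change of the nonlinearity is used. The proof uses small high-frequency waves on a light cone as a control.
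\end{abstract}

\maketitle

\section{Introduction}

We study radial solutions $u:\R^d\times\R\to\R^N$ of
\begin{equation}\label{nlw}
u_{tt}+\Big(-\Delta+\frac a{|x|^2}\Big)u=-|u|^{p-1}u
\end{equation}
under the standing assumptions
\begin{equation}\label{range}
3\le d\le6,\qquad 1+\tfrac4{d-1}\le p<1+\tfrac4{d-2},\qquad a>-\tfrac{(d-2)^2}4+\Big(\tfrac{(d-2)p-d}{2p}\Big)^2 .
\end{equation}
These allow $a=0$. The conserved energy is
\[
E=\int_{\R^d}\Big(\frac12|\nabla u|^2+\frac12|u_t|^2+\frac a2\frac{|u|^2}{|x|^2}+\frac{|u|^{p+1}}{p+1}\Big)dx .
\]
A solution \emph{scatters} if it approaches a finite-energy free wave in $\dot H^1\times L^2$ as $t\to+\infty$.

\subsection{Background and motivations}
At the energy critical power, finite energy implies scattering; see \cite{Gri,BG} for $a=0$ and \cite{MMZ} for the potential. Below this power the known theorems ask for more than finite energy. Ginibre--Velo \cite{GV} assume finite conformal energy, and Yang \cite{Ya} a weaker weighted energy. Dodson \cite{Do} treats radial data in the critical Sobolev space, and Du--Liu \cite{DL} have recently extended this to \eqref{nlw}.

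Shen \cite{Sh1,Sh2} described what finite energy alone gives for radial solutions when $a=0$. The solution scatters outside every light cone. Any remaining energy, which he calls \emph{retarded}, lags behind the cone $|x|=t$ by a distance tending to infinity. Miao--Shen--Zhao \cite{MSZ} proved exterior scattering under \eqref{range}. They also proved full scattering provided
\begin{equation}\label{weight}
\int(1+|x|^{\kappa})\big(|\nabla u_0|^2+|u_1|^2+|u_0|^{p+1}\big)dx<\infty,\qquad \kappa\ge\tfrac{(d+2)-(d-2)p}{p+1},
\end{equation}
where $(u_0,u_1)$ are the initial data. They record scattering in the energy space as an open problem. For radial solutions the question is whether retarded energy can exist.

\subsection{Main results}
We show that it can, when the field has enough components.

\begin{theorem}\label{main}
Assume \eqref{range}, $p\ne3$ and $N\ge28$. For every $\delta>0$ there is a radial solution of \eqref{nlw} with energy $0<E<\delta$ such that
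\begin{equation}\label{ret}
\limsup_{t\to+\infty}\ \frac12\int_{|x|<t-R}\big(|\nabla u|^2+|u_t|^2\big)dx\ \ge\ (1-\delta)E\qquad\text{for every }R>0 .
\end{equation}
In particular, for $\delta<1$ this solution does not scatter.
\end{theorem}

For a free wave the left side of \eqref{ret} tends to zero as $R\to\infty$ \cite[Proposition 5.2]{MSZ}. This gives the last assertion.

\begin{remark}
The arguments of \cite{Sh1,Sh2,MSZ} rest on energy fluxes, Morawetz estimates and characteristic lines, which are insensitive to $N$. Theorem \ref{main} shows that no such argument can lower $\kappa$ to $0$ in \eqref{weight}, even for small energy.
\end{remark}

\begin{remark}
We do not settle the scalar equation $N=1$. Our proof needs the extra components to keep different waves apart. The condition $p\neq3$ excludes only the pair $(d,p)=(3,3)$, and enters only in Lemma \ref{dust}.
\end{remark}

We now outline the proof. Near the light cone and far from the origin, \eqref{nlw} is close to $w_{sT}=-|w|^{p-1}w$. Here $s$ is the retarded time and $T<0$ is a compactified advanced time. We prescribe $w$ on $s=0$, with finite energy flux, so that energy reaches $s=\infty$ before $T=0$. There are three ingredients.

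First, a rapid oscillation $W(T)$ in the boundary data travels through the solution and replaces the potential $|w|^{p+1}$ by its average over the values of $W$. In this way every small change of the potential can be produced at a small cost in energy.

Second, for a slightly changed potential we build an approximate solution in stages. In each stage a weak beam enters at $s=0$, absorbs almost all the energy of the previous beam, and carries it much farther out.

Third, the approximate solution traces an embedded curve in the target, so any small force along it is essentially a gradient. We use further oscillations as a feedback that cancels the errors. No stability of the approximate solution is needed.

Several of these ideas have precedents. Designing a potential along an embedded solution is due to Tao \cite{Ta}; there the potential is part of the equation, whereas here the solution generates it. High-frequency waves acting as null dust are familiar in general relativity \cite{Bu,HL,LR}, and replacing a measure by a rapidly switching function is the relaxation method of control theory \cite{Wa}. We use Grenier's form of the WKB expansion \cite{Gre}, and treat the vacuum in the spirit of Alazard--Carles \cite{AC}. The passage from the wave equation to relativistic fluids was used for blow-up in \cite{SWZ}. The energy transfer imitates a parametric amplifier and obeys the relations of Manley--Rowe \cite{MR}.

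\subsection{The structure of this paper}
Section \ref{s2} treats the characteristic problem and the averaged potentials, and fixes the stages. Section \ref{s3} describes one stage to leading order. Section \ref{s4} corrects it to all orders. Section \ref{s5} constructs the feedback, and Section \ref{s6} proves Theorem \ref{main}.

It suffices to take $N=28$, and we identify $\R^{28}$ with $\C^{14}$. Gradients and the product $u\cdot u'$ refer to the real structure, and $\langle\cdot,\cdot\rangle$ is the Hermitian product. We put
\[
F(u)=\frac{|u|^{p+1}}{p+1},\qquad f=\nabla F,\qquad q=\frac{p-1}2\in\Big[\frac25,2\Big).
\]
We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$.

\section{Technical lemmas and well-posedness theory}\label{s2}

\subsection{The characteristic problem}
Let $r=|x|$, $y=t-r$, $v=t+r$ and $\sw=r^{(d-1)/2}u$. Then
\begin{equation}\label{null}
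4\sw_{yv}+\lambda r^{-2}\sw+r^{-\theta}f(\sw)=0,
\end{equation}
where $\lambda=a+\frac{(d-1)(d-3)}4>-\frac14$ and $\theta=\frac{(d-1)(p-1)}2\ge2$.

We use \cite[Propositions 2.5 and 3.1]{MSZ}, whose proofs apply without change for any $N$. Finite-energy data give a unique global solution in the Strichartz class, and its energy is conserved. As usual, it has finite speed of propagation. For radial solutions the flux estimate and its time reversal give
\begin{equation}\label{flux}
\int_{y=\rm const}r^{-\theta}|\sw|^{p+1}dv+\int_{v=\rm const}|\sw_y|^2dy\lesssim E .
\end{equation}

\begin{lemma}\label{goursat}
Let $\varphi\in H^1_{\rm loc}([v_0,\infty))$ vanish at $v_0>0$ and on a sequence $v_n\to\infty$, and let $\int(|\varphi'|^2+v^{-\theta}|\varphi|^{p+1})dv<\infty$. There is a radial solution with $\sw=\varphi$ on $\{y=0,\ v\ge v_0\}$, with $\sw=0$ on $\{y\ge0,\ v\le v_0,\ t\ge v_0/2\}$, and with
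\begin{equation}\label{Ebound}
E\le|S^{d-1}|\int_{v_0}^\infty\Big(|\varphi'|^2+\lambda\frac{|\varphi|^2}{v^2}+\frac12\Big(\frac v2\Big)^{-\theta}F(\varphi)\Big)dv .
\end{equation}
Its restriction to $\{y\ge0,\ v_0\le v\le v'\}$ depends only on $\varphi|_{[v_0,v']}$.
\end{lemma}

\begin{proof}
Put $t_0=v_0/2$. Solve \eqref{null} backwards in $\{y\le0,\ v\le v_n,\ t\ge t_0\}$, with data $\varphi$ on $y=0$ and $0$ on $v=v_n$. This region avoids the axis, so Picard iteration applies locally. The energy on a time slice equals the flux through the later part of $y=0$. Together with Hardy's inequality and $\lambda>-1/4$, this bounds the solution in the whole region, uniformly in $n$.

At $t=t_0$ extend the data by zero to $r<t_0$ and to $r>v_n-t_0$. A subsequence converges weakly in the energy space, and the solutions converge locally uniformly. The limit data satisfy \eqref{Ebound} by lower semicontinuity. By uniqueness away from the axis, the global solution with these data has trace $\varphi$.

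Suppose that two such solutions have the same trace up to $v'$, and agree on $\{y\ge0,\ v_0\le v\le v_1\}$ with $v_1<v'$. Uniqueness in the rectangle $0\le y\le\frac34v_1$, $v_1\le v\le v'$, followed by finite speed of propagation from $t=\frac34v_1$, replaces $v_1$ by $\min(\frac32v_1,v')$. Iteration gives the last assertion.
\end{proof}

\subsection{Averaged potentials}
Let $\varrho$ be the probability density on $\R^{28}$ proportional to $(1+|u|^2)^{-(30+p)/2}$. For small $\beta>0$ put
\[
G=(1-\beta)F+\beta\big(F*\varrho-F*\varrho(0)\big),\qquad \nabla G(u)=V(|u|^2)u,
\]
and let $\mu=V(0)$ and $\Pi(\rho)=\int_0^\rho V$.

\begin{lemma}\label{base}
The function $V$ is increasing, $\mu\approx\beta$, $G\ge\frac\mu2|u|^2$ and $G\approx\beta|u|^2+|u|^{p+1}$. For $0<\rho\le16$,
\[
V'\approx\rho^{q-1}+\beta,\qquad|(\rho\partial_\rho)^jV'|\lesssim_jV',\qquad3V'+\rho V''\gtrsim V' .
\]
\end{lemma}

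\begin{proof}
We have $V=(1-\beta)\rho^q+\beta V_1$, where $28V_1(|u|^2)$ is the mean of $\Delta(F*\varrho)>0$ over the ball of radius $|u|$. Since $\Delta^2F$ is a positive multiple of $|u|^{p-3}$, the smooth function $V_1$ satisfies $V_1'>0$ on $[0,\infty)$. The last inequality holds for $\rho^q$, and for $V_1$ near $\rho=0$. Away from $0$ the term $\beta V_1$ is a small perturbation. The other claims follow directly.
\end{proof}

\begin{lemma}[Null dust]\label{dust}
There is $c_*>0$ with the following property. If $h$ is supported in $\{|u|\le4\}$, $\|h\|_{C^{40}}\le c_*\beta$ and $0<\delta<\beta$, then some $W\in C_c^\infty((0,1);\R^{28})$ satisfies
\[
\|W\|_{C^1}\le\delta^{-C},\qquad\int_0^1(|W|+|W|^{p+1})\lesssim\beta,
\]
\[
\Big|\int_0^1f(u+W)-\nabla(G+h)(u)\Big|\lesssim\delta(1+|u|)^p\quad\text{for all }u .
\]
\end{lemma}

\begin{proof}
Since $p+1$ is not an even integer, $\widehat F(\zeta)=c|\zeta|^{-29-p}$ for $\zeta\neq0$, with $c\ne0$. Define $\varsigma$ by $\widehat\varsigma=c^{-1}|\zeta|^{29+p}\widehat h$. Then
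\[
|\varsigma(u)|\lesssim\|h\|_{C^{40}}(1+|u|)^{-57-p},
\]
and the moments of $\varsigma$ of order at most $28$ vanish. By Taylor's formula $F*\varsigma$ tends to zero at infinity. As $F*\varsigma-h$ is a polynomial, $F*\varsigma=h$.

For small $c_*$ we have $|\varsigma|\le\beta\varrho$. Hence $\pi=(1-\beta)\delta_0+(\beta\varrho+\varsigma)du$ is a probability measure, and $f*\pi=\nabla(G+h)$. Reflect $\pi$ in the origin, move its mass in $\{|u|>1/\delta\}$ to $0$, and round the rest to a grid of mesh $\delta^{p+1}$. This changes the average of $f$ by $O(\delta(1+|u|)^p)$. The new measure is the distribution of a step function with at most $\delta^{-C}$ steps. Smoothing its jumps on a set of measure $\delta^{C'}$, with $C'$ large, gives $W$.
\end{proof}

\subsection{The stages}
We fix constants in the order
\[
1\ll K\ll J\ll J_1\ll J_2\ll\eta^{-1}\ll k_0 .
\]
For $k\ge k_0$ put
\[
\La_k=\exp((1+\eta)^k),\qquad\e_k=\La_k^{-K},\qquad\beta_k=k^{-2},\qquad\ell_k=\La_k^{1/\eta}.
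\]
Thus $\ell_{k+1}=\La_k\ell_k$ and $\exp(k^C)=\La_k^{o(1)}$. In stage $k$ we use $G,V,\Pi,\mu$ with $\beta=\beta_k$, and we usually omit the index $k$.

In \eqref{Ek} we shall define numbers $\mathcal E_k$ with $\mathcal E_{k_0}=1$ and $\mathcal E_{k+1}=\mathcal E_k(1+O(\beta_k))$. Hence $\mathcal E_k=1+O(1/k_0)$. Put
\[
\mathsf e_k=\frac{\mathcal E_k}{\La_k\Pi_k(1)},\qquad A_k^2=\mathsf e_k\ell_k\e_k^2,\qquad\tau_k=\mathsf e_kA_k^{-p-1},
\]
and let $\mathsf T=-\frac14\int_v^\infty(v'/2)^{-\theta}dv'$. The variables $(s,T,w)$ of stage $k$ are given by
\[
y=\ell_ks,\qquad\mathsf T=\mathsf T_k+\tau_kT,\qquad\sw=A_kw .
\]
Write $I_j=[-j\beta\La,\La+j\beta\La]$. Stage $k$ is the interval $T\in I_8$. Its length in $\mathsf T$ is $\approx A_k^{-p-1}$, so we can choose $\mathsf T_k$ such that consecutive stages abut and accumulate at $\mathsf T=0$. Let $v_0$ be the beginning of stage $k_0$.

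During stage $k$ we have $v\approx A_k^{(p+1)/(\theta-1)}$. This exponent exceeds $2$ precisely because $p$ is energy subcritical. Therefore
\begin{equation}\label{far}
(A^2+\ell)/v\le\La^{-c/\eta},
\end{equation}
with $c=c(d,p)>0$. For $0\le s\le\La^{20J}$, and with a smaller $c$, equation \eqref{null} becomes
\begin{equation}\label{model}
\e^2w_{sT}+f(w)=O\big(\La^{-c/\eta}(1+|w|)^p\big).
\end{equation}
Moreover
\begin{equation}\label{units}
\int|\sw_y|^2dy=\mathsf e\int\e^2|w_s|^2ds,\qquad\int\frac12\Big(\frac v2\Big)^{-\theta}F(\sw)\,dv=\mathsf e\int2F(w)\,dT .
\end{equation}

Consider a wave $w=be^{i\phi/\e}$. On passing from stage $k-1$ to stage $k$, lengths are divided by $\La_{k-1}$ and $|b|^2$ is divided by $(A_k/A_{k-1})^2$. The wave number $\phi_s$ is multiplied by $M=\La_{k-1}\e_k/\e_{k-1}$. All three factors are $\La^{1+O(K\eta)}$.

A quantity is \emph{negligible} if it is $O(\La^{-N_1})$, where $N_1$ may be fixed as large as we wish. In a bound $k^C$ the exponent does not depend on $k$.

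\section{Energy transfer in geometric optics}\label{s3}

For a wave $be^{i\phi/\e}$ with real phase and complex amplitude, put $\xi=\phi_s$, $\omega=\phi_T$ and $\rho=|b|^2$. Then
\begin{equation}\label{wkb}
\begin{aligned}
(\e^2\partial_s\partial_T+V)(be^{i\phi/\e})&=e^{i\phi/\e}\big[(V-\xi\omega)b+i\e\mathcal Db\big],\\
\mathcal Db&=\xi b_T+\omega b_s+\phi_{sT}b-i\e b_{sT}.
\end{aligned}
\end{equation}
At $\e=0$ we have $2\operatorname{Re}\langle\mathcal Db,b\rangle=(\rho\xi)_T+(\rho\omega)_s$. The \emph{rays} are the integral curves of $\mathcal L=\xi\partial_T+\omega\partial_s$.

Given a pair $D$ of vector fields, $\Sy$ denotes the class of functions $z$ with $|D^\gamma z|\le\exp(k^{C_\gamma})$ for all $\gamma$. A \emph{weight} is a nonvanishing function $z$ with $D\log z\in\Sy$. Let $\fl=\exp(-\log^2\La)$, which is negligible. All cut-off functions $\chi$ are built from $e^{-1/x}$. On their natural scale they satisfy $|\partial^j\chi|\lesssim_j(1+|\log\chi|)^{2j}\chi$, and so do their primitives near the ends of the support. Thus $\fl+\chi$ is a weight.

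\subsection{The beam}
In this subsection $D=(\La\partial_s,\La\partial_T)$. A single wave obeys, to leading order,
\begin{equation}\label{euler}
\xi\omega=V(\rho),\qquad(\rho\xi)_T+(\rho\omega)_s=0,
\end{equation}
and hence $(\rho\xi^2)_T+\Pi(\rho)_s=0$. Put $g=\rho V'/V$. The \emph{label} of a ray is the time at which it meets $s=0$.

\begin{lemma}\label{beam}
System \eqref{euler} has a smooth solution $(\phi^b,\rho^b)$ on $\{s\ge0,\ T\le(1+9\beta)\La\}$ with the following properties.
\begin{enumerate}
\item[(i)] $\rho(0,T)=\fl+(1-\fl)\chi(T)$, where $\chi=1$ on $I_6$ and $\chi=0$ outside $I_7$. For $T\in I_5$ and $s\le c\beta\La$ we have $\rho=\omega=1$ and $\xi=V(1)$.
\item[(ii)] $\rho$ is a weight, and is unimodal in $s$. The quantities $\xi$, $\omega$ and the absolute values of the first derivatives of the label lie between $k^{-C}$ and $k^C$. The $D$-derivatives of any fixed order of $\rho$, $\xi$, $\omega$, $\sqrt g$ and of the label divided by $\La$ are $O(k^C)$. So are $\sqrt g\,D\log\rho$ and $\La\mathcal L\log\rho$.
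\item[(iii)] At the end of the stage $\rho=\fl$ unless $k^{-C}\le s/\La\le k^C$. On this interval $\int\rho\xi^2ds=\La\Pi(1)(1+O(\beta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cosh z=1+g$ with $z>0$. The simple waves of \eqref{euler} are given by
\[
\frac{\rho\,\xi'(\rho)}\xi=\frac{e^{\pm z}-1}2,\qquad\frac{\rho\,\omega'(\rho)}\omega=\frac{e^{\mp z}-1}2,
\]
with $\rho$ constant along the lines $ds/dT=c_\pm=e^{\mp z}\omega/\xi$. A computation gives
\[
\frac{\rho\,c_\pm'}{c_\pm}=\mp\frac{g\,(3+\rho V''/V')}{\sinh z}.
\]
By Lemma \ref{base} the quotient on the right is $\approx\sinh z$. Take $\chi$ monotone on each side of $I_6$, and use the upper sign while $\chi$ increases and the lower sign while it decreases. In both cases a line leaving $s=0$ at a later time $T_0$ is slower. Hence $T=T_0+s/c_\pm$ satisfies $\partial T/\partial T_0\ge1$, and the lines do not cross. The two fans do not meet within the given time range.

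Since $g\lesssim\min(1,\rho^{\min(q,1)}/\beta)$, we have $\int_0^1z\,d\rho/\rho\lesssim\log k$. This gives the bounds for $\xi,\omega,c_\pm$, and then the derivative bounds for $\rho,\xi,\omega,\sqrt g$.

Put $Y=\partial_{T_0}(1/c_\pm)$, so that $0\le Y\le k^C/\La$. Along a ray,
\[
\Big|\frac{d\log\rho}{ds}\Big|\lesssim\frac{|1-e^{\mp z}|}{\sinh z}\,\frac{Y}{1+sY}\lesssim\frac1{s+k^{-C}\La}.
\]
So $\rho$ changes along a ray by a factor between $k^{-C}$ and $k^C$. The $T$-derivative of the label is the ratio of $\rho\omega$ to its value at $s=0$ on the same ray. This gives the bounds for the label. Part (iii) follows from the conservation of $\rho\xi^2$.
\end{proof}

We now define
\begin{equation}\label{Ek}
\mathcal E_{k+1}=\mathsf e_k\int\rho^b(\xi^b)^2ds\qquad\text{at the end of stage }k,
\end{equation}
the integral being that of (iii).

The beam takes values in $\C^4$. Its leading amplitude is $\sqrt{\rho^b}$ times the following unit vector, which is a function of the label:
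\[
(\beta^2\cos\vartheta,\ \beta^2\sin\vartheta,\ e_3,\ e_4).
\]
The first two components are the \emph{markers}. The angle $\vartheta$ is increasing, lies in the middle third of $\mathcal I_k=(\frac1{k+1},\frac1k)$, and satisfies $\vartheta'\gtrsim k^{-2}/\La$ on $I_9$. The functions $e_3,e_4$ are positive weights. Each is $O(\fl)$ outside the middle parts of a periodic family of intervals, its \emph{pieces}. The pieces and the gaps between them have length $\approx k^{-C_1}\La$, with $C_1$ chosen below.

\subsection{The source}
Let $k>k_0$. At the beginning of stage $k$ the previous beam has, to leading order, wave number $M\xi_P(s)$. Its components have $\rho_c\xi=(\La/M)\mathcal J_c(s)$, $1\le c\le4$. With $\mathcal J=\sum\mathcal J_c$, \eqref{Ek} gives $\int\mathcal J\xi_P\,ds=\Pi(1)$. This wave is negligible outside $[3s_1,s_2-1]$, where $s_1=k^{-C}$ and $s_2=k^C$. Put $s_3=s_2+2$.

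The new beam should gain the energy of the old one while crossing it. The ideal density $\rho_*$ and the ideal rate of absorption $R_*$ are
\[
\Pi(\rho_*(s))=\Pi(1)-(1-2\beta)\int_s^{s_2}\mathcal J\xi_P,\qquad R_*=\frac{(1-2\beta)\xi_P}{V(\rho_*)} .
\]
Then $\rho_*\gtrsim\beta$ and $\rho_*'=R_*\mathcal J$. Choose $s_*$ with $\int_{s_*}^{s_2}\mathcal J\xi_P=\beta^{10}$.

For $c=3,4$ we define $R_c\le R_*$. If a piece of $e_c$ and its two adjacent gaps lie in $(2s_1,s_*)$, then $R_c$ on that piece is the minimum of $R_*$ over these three intervals. On the other pieces $R_c=0$, and in the gaps we interpolate monotonically. Put
\[
\tilde\rho=1-\int_s^{s_2}(R_3\mathcal J_3+R_4\mathcal J_4),\qquad\rho_\kappa=1-\kappa(1-\tilde\rho)\quad(0\le\kappa\le1).
\]
The bounds for $R_*$ do not involve the pieces. So for large $C_1$ we have $0\le\tilde\rho-\rho_*\lesssim\beta^3$, and hence $V(\tilde\rho)\le(1+C\beta^2)V(\rho_*)$.

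Let $\iota=k^{-C_3}$, with $C_3$ chosen in Section \ref{s4}, and let $L\approx\iota^{-50}$ be an odd integer. The times $T_j=j\La/L$ divide $I_0$ into $L$ steps. Let $\chi_j$ be a cut-off on $[T_{j-1},T_j]$ that vanishes within $\iota$ of the ends and equals $1$ beyond $2\iota$ from them. Choose $\kappa_j\in[0,1]$ with
\[
\kappa_1=\kappa_L=0,\qquad|\kappa_{j+1}-\kappa_j|\lesssim\frac1{\beta^3L},\qquad\kappa_j=1\ \text{ for }\ \beta^3\le\frac jL\le1-\beta^3 .
\]
Since $V(\rho_*)\gtrsim\beta$,
\begin{equation}\label{shift}
\frac1L\sum_j\kappa_jR_cV(\rho_{\kappa_j})\le(1+C\beta^2)R_*V(\rho_*)\le(1-\beta)\xi_P .
\end{equation}
Let $\kappa(T)$ equal $\kappa_j$ on $\operatorname{supp}\chi_j$, interpolate smoothly in between, and vanish outside $I_0$. For $T\in I_5$ define $\Phi$ by
\[
\Phi_s=V(\rho_{\kappa(T)}),\qquad T+\Phi=\phi^b\quad\text{for }s\ge s_* .
\]
Thus $\Phi_T=0$ on $\operatorname{supp}\chi_j$. Let $\chi_0(s)$ equal $0$ for $s\le s_1/2$ and $1$ for $s\ge0.9s_1$.

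\begin{lemma}\label{source}
On $0\le s\le s_3$ there is a smooth solution $(\phi^0,\rho^0)$ of
\[
\xi\omega=V(\rho)-E^0,\qquad(\rho\xi)_T+(\rho\omega)_s=\sum_j\chi_j\kappa_j\tilde\rho' ,
\]
where $E^0$ is supported in $[s_1/2,s_*]\times I_1$. It equals the beam for $s\ge s_*$ and for $T\notin I_1$, and $\phi^0=T+\Phi$ on $[s_1,s_3]\times I_5$. For $T\in I_5$,
\begin{equation}\label{small}
\|\rho^0-\rho_{\kappa(T)}\|_{C^{42}_s}+\|E^0\|_{C^{42}_s}+|\partial_T(\xi^0/\omega^0)|\le k^C\iota,
\end{equation}
with $C$ independent of $C_3$. There the derivatives of $\rho^0,\xi^0,\omega^0,E^0$ of any fixed order are $O(k^C)$. Their $T$-derivatives vanish at distance greater than $k^C$ from all $T_j$.
\end{lemma}

\begin{proof}
First use the phase $T+\Phi$ for all $s$, and solve the second equation leftwards from $\rho=1$ at $s=s_*$. Call the solution $\rho^1$, and put $E^1=V(\rho^1)-\Phi_s(1+\Phi_T)$.

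The difference $\rho^1-\rho_\kappa$ solves a transport equation whose source is supported where $|T-T_j|\le2\iota$ for some $j$. This source is $(\sum\chi_j-1)\kappa\tilde\rho'$ plus terms containing $\kappa'=O(k^C/(L\iota))$. Outside these short intervals the rays are the level curves of $T-\Phi$. A ray crosses the strip in time $k^C$, so it meets at most one such interval. This proves \eqref{small} for $\rho^1$ and $E^1$.

The function $\tilde\rho'$ vanishes for $s\le2s_1$. So for $s\le s_1$ the same smallness holds for all derivatives in $(s,T)$ of order at most $45$, by the choice of $L$.

Now put $E^0=\chi_0E^1$ and solve the system leftwards from $s=s_1$. With $s$ as the evolution variable it is strictly hyperbolic. Near each $T_j$ the data and the force are within $k^C\iota$ in $C^{45}$ of a constant state. The linearization at that state has constant coefficients and a solution operator bounded by $k^C$. For large $C_3$, Duhamel's formula and a continuity argument give a solution down to $s=0$ with the stated bounds. By uniqueness it agrees with the first solution for $s\ge0.9s_1$. Finite speed of propagation gives the last assertion.
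\end{proof}

\subsection{Waves and reactions}
The source in Lemma \ref{source} is supplied by resonant interactions. The following waves $b_\nu e^{i\phi_\nu/\e}$ are present in stage $k$.
\begin{itemize}
\item The beam, $\nu=0$. It is \emph{generation} $k$.
\item A fast scalar wave, the \emph{idler} $\nu=I$. With $n=\lfloor\La^{1/2}\rfloor$, its phase is $nT+\Phi/n$ for $s\ge s_1$.
\item Generation $k-1$. It consists of scalar waves $(c,j)$, with $0\le j\le L$ for $c=3,4$ and $j=0,1$ for $c=1,2$, and of one more scalar wave $\nu=*$. Initially $(c,0)$ is the $c$-th component of the previous beam. The other amplitudes are initially $\fl$ times that of $(c,0)$, or of $(1,0)$ in the case of $*$.
\item Generations $k-2,\dots,k-10J$, as left by the previous stage. Each consists of five scalar waves.
\end{itemize}
We call the waves of generations less than $k$ \emph{slow}. Up to factors $\La^{\pm1/20}$, generation $k-i$ has
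\begin{equation}\label{old}
s\approx\La^{1-i},\qquad\xi\approx\La^i,\qquad\rho\lesssim\La^{-i}.
\end{equation}
Thus different slow generations occupy disjoint intervals. Each slow wave is considered only on its own interval, and the idler only for $T\in I_4$.

A \emph{reaction} $A\to B$ between slow waves has a multiplicity $m\ge0$ and a prescribed rate $\mathsf r\ge0$. Put $\sigma=\mathsf r\,\xi_A^{\rm in}|b_A|^2$, where $\xi_A^{\rm in}$ is the initial wave number. The reaction contributes
\begin{equation}\label{MR}
-\sigma,\qquad\sigma,\qquad mn\sigma,\qquad-m\sigma
\end{equation}
to the sources $\sigma_A,\sigma_B,\sigma_0,\sigma_I$ of the four waves involved. The initial phase of $B$ is defined by
\[
\partial_s\phi_B=\partial_s\phi_A-m(n-1/n)\Phi_s,
\]
where $\Phi_s$ is evaluated on the support of $\mathsf r$. There it does not depend on $T$. We use three kinds of reactions.

\smallskip
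(1) \emph{The ladders} $(c,j-1)\to(c,j)$, for $c=3,4$. Let $\Theta_j$ be the primitive of $\chi_j$, normalized to increase from $0$ to $1$, and let
\[
\mathsf r=\Theta_j'/(1-\Theta_j+\fl).
\]
On each piece $m=\lfloor\kappa_jR_cM/(nL)\rfloor$, and in the gaps $m$ is interpolated in the same way as $R_c$.

During step $j$ the quantity $\rho\xi$ passes from $(c,j-1)$ to $(c,j)$, up to a negligible remainder. The resulting source $\sum mn\sigma$ equals $\sum\chi_j\kappa_j\tilde\rho'+O(\La^{-1/3})$, as Lemma \ref{source} requires. By \eqref{shift}, all wave numbers stay above $\beta M\xi_P/2$.

\smallskip
(2) \emph{The absorber} $(1,0)\to*$, with $m=1$ and $\mathsf r=\La^{-2}\chi(s)\chi(T)$. Here $\chi(T)$ equals $1$ on $I_0$ and is supported in $I_1$. The cut-off $\chi(s)$ lives on an interval of length $k^{-C}$ to the right of $s_*$ on which $\mathcal J_1\ge k^{-C}$.

This reaction converts only a fraction $O(1/\La)$ of the marker. Its purpose is to keep the idler away from zero: the leading density
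\[
|b_I|^2=\fl+\frac1n\int_s^{s_3}\sum m\sigma
\]
is at least $\La^{-3}$ on $[0,s_*]\times I_0$.

\smallskip
(3) \emph{The transfer of the markers} $(c,0)\to(c,1)$, for $c=1,2$, with $m=0$. The rate is as in (1), and is supported in the later half of $I_2\setminus I_1$.

\smallskip
To keep reacting waves in resonance we introduce detunings $\mathsf d_\nu(s,T)$. In each ladder we require that $\xi_{c,j}+\mathsf d_{c,j}$ be independent of $j$. It equals $\xi_{c,i}$ on $\operatorname{supp}\chi_i$, is interpolated in between, and equals $\xi_{c,0}$ before $I_0$ and $\xi_{c,L}$ after $I_0$. We let $\mathsf d_*=(n-1/n)V(1)$ until the end of $I_1$, and cut it off before the end of $I_2$. All other detunings are zero.

Finally, let
\[
\Omega(s,T)=k^{-C_2}\chi(s)\chi(T).
\]
The two cut-offs here equal $1$ on $[s_1/4,s_2+1]$ and on $I_3$, and are supported in $(s_1/8,s_3)$ and in $I_4$. Let $\mathsf J$ be the generator of rotations of the two markers of the beam. In stage $k_0$ only the beam is present, and $\Omega=0$.

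\section{Approximate solutions}\label{s4}

In the strip $0\le s\le s_3$ we define $\Sy$ by
\[
D=\big((s+\La^{-20J})\partial_s,\ \mathsf t\,\partial_T\big),
\]
where $\mathsf t(T)\approx1+\min_j|T-T_j|$ is smooth. Note that $\int dT/\mathsf t\le\exp(k^C)$. All leading amplitudes of Section \ref{s3} are weights.

With $V=V(\sum_\nu|b_\nu|^2)$, we consider the system
\begin{gather}
\mathcal D_0b_0=\frac{\sigma_0}{2|b_0|^2}b_0-\Omega\omega_0\mathsf Jb_0,\qquad\mathcal D_\nu b_\nu=\frac{\sigma_\nu}{2|b_\nu|^2}b_\nu\quad(\nu\ne0),\label{amp}\\
\xi_0\omega_0=V-E_0,\qquad\xi_I=\chi_0\frac{\Phi_s}n+(1-\chi_0)\frac V{\omega_I},\label{eik}\\
\omega_\nu(\xi_\nu+\mathsf d_\nu)=V\quad(\nu\text{ slow}).\label{eiks}
\end{gather}
The function $E_0$ is one of the unknowns. In the sum defining $V$, each wave $\nu\ne0$ is cut off near the ends of its domain, where it is negligible. The slow waves have data at the beginning of the stage. The beam and the idler have data at $s=s_3$.

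\subsection{Correction to all orders}

\begin{proposition}\label{formal}
System \eqref{amp}--\eqref{eiks} can be solved up to negligible relative errors, with the following properties.
\begin{enumerate}
\item[(i)] For $s\ge s_3$ only the beam is present and $E_0=0$. There it differs from the beam of Section \ref{s3} by relative corrections in $\e\Sy$, and does not depend on the other waves.
\item[(ii)] In the strip, the relative corrections to the leading values of $\xi_\nu$, $\omega_\nu$ and each component of $b_\nu$ lie in $\La^{-1/4}\Sy$.
\item[(iii)] $E_0$ is supported in $[s_1/2,s_3)\times I_3$, and $E_0-E^0\in\La^{-1/4}\Sy$. For $s\ge s_2$ we have $E_0\in\e\Sy$.
\item[(iv)] $\phi_0-(T+\Phi)\in\e\Sy$ on $[s_1,s_3]\times I_1$. In each reaction $\phi_B-\phi_A$ keeps its initial value until the reaction ends.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the linearized beam.} Linearize at the solution of Lemma \ref{beam} or Lemma \ref{source}. Put $\mathsf u=\xi/\omega$ and $g=\rho V'/(\xi\omega)$. In the unknowns $o=\delta\omega/\omega$ and $j=\delta\rho/\rho+o$, the equations $\omega_s=\xi_T$ and the continuity equation have the principal part
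\[
o_s+\mathsf u(1+g)o_T-\mathsf ug\,j_T,\qquad j_s+\mathsf u(1+g)j_T-\mathsf u(2+g)o_T .
\]
In the variables $o$ and $j\sqrt{g/(2+g)}$ this is symmetric, with off-diagonal entry $-\mathsf u\sqrt{g(2+g)}$. Apart from derivatives of $\xi$, $\omega$, $\sqrt g$ and the source divided by $\rho$, the lower order coefficients involve only $\mathcal L\log\rho$ and $\sqrt g\,\partial_T\log\rho$.

By Lemmas \ref{beam} and \ref{source}, these coefficients and the $C^1$ norm of the principal part are $O(k^C)$. So is the length of the $s$-interval. For the beam outside the strip, this is in the variables $(s/\La,T/\La)$. The energy estimate in the evolution variable $s$ therefore loses only a factor $\exp(k^C)$.

We commute with $T$-derivatives on intervals of length $\mathsf t$, using finite speed of propagation, and read off the $s$-derivatives from the equations. We then recover $j$ from the second equation, regarded as a transport equation. The relative corrections of the four components of $b_0$ solve transport equations along the rays. Thus forces in $\Sy$ give solutions in $\Sy$. The unweighted $s$-derivatives of $o$ and of $\delta b_0/b_0$ also lie in $\Sy$.

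\emph{Step 2: the beam alone.} On $s\ge0$, with no other waves and $\Omega=0$, the only error comes from $\e b_{sT}$. Each application of Step 1, with zero data at $s=0$, gains a factor $\e$. Finitely many applications give (i). The phase changes by an element of $\e\Sy$.

\emph{Step 3: the strip.} We start from the following approximation. The beam has phase $\phi^0$. Its amplitude is transported from $s=s_3$ by \eqref{amp} with $\e=0$ and with the source of Lemma \ref{source}. To this we apply the corrections of Step 2, so that the two constructions agree near $s=s_3$. The idler has the density given in Section \ref{s3}. Its wave number is given by \eqref{eik} with $V(\rho^0)$ and $\omega_I=n$. The slow waves solve \eqref{eiks} and $\partial_T(\rho\xi)=\sigma_\nu$, with $V(\rho^0)$ and with frozen wave numbers. The relative errors lie in $\La^{-1/3}\Sy$.

In the linearized system the following terms also carry a factor in $\La^{-1/3}\Sy$.
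\begin{itemize}
\item The effect of the waves $\nu\neq0$ on $V$. It is of order $(\sum_{\nu\ne0}\rho_\nu)^{\min(q,1)}$ by Lemma \ref{base}.
\item For a slow wave, the terms $\omega b_s$, $\phi_{sT}b$ and the change of $\xi$. Over the stage they have relative size $\La/(s\xi^2)$, which is small by \eqref{old}.
\item For the idler, the terms $\xi b_T$, $\phi_{sT}b$ and the change of $\omega$. They have relative size $n^{-2}$.
\item The terms $\e b_{sT}$.
\end{itemize}
Without them the system is triangular. We solve first for the slow amplitudes, then for the beam, and last for the slow phases and the idler.

For $\nu\ne0$ these are ordinary differential equations, in $T$ for slow waves and in $-s$ for the idler. For instance, the relative correction $z_B=\operatorname{Re}(\delta b_B/b_B)$ satisfies
\[
\partial_Tz_B+\frac{\sigma}{\rho_B\xi_B}(z_B-z_A)\in\mathsf t^{-1}\Sy .
\]
The coefficient is nonnegative and lies in $\mathsf t^{-1}\Sy$, so $z_B\in\Sy$. The idler is treated in the same way. There are only $k^C$ waves, so all bounds remain in $\Sy$. Reacting waves receive identical phase corrections until their reaction ends, because their equations \eqref{eiks} coincide.

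For the beam we use the freedom in $E_0$. Let $\chi_Z$ equal $1$ on $[s_1,s_3]\times I_2$ and be supported in $[s_1/2,s_3]\times I_3$. First solve the amplitude equation leftwards with no change of phase, and let $\delta E_0$ be the resulting defect in \eqref{eik}. Multiply this correction and $\delta E_0$ by $\chi_Z$. The remaining force vanishes on $[s_1,s_3]\times I_2$. We remove it by Step 1, solving leftwards. By finite speed of propagation the phase is unchanged on $[s_1,s_3]\times I_1$.

Each round of corrections gains a factor $\La^{-1/3+o(1)}$, since the quadratic terms are equally small. We work on a slightly longer time interval, and stop after finitely many rounds. For $s\ge s_2$ the initial error lies in $\e\Sy$, and the corrections there depend only on errors at larger $s$. This proves (ii)--(iv).
\end{proof}

By (i), a generation is created independently of the past, and it is kept for only $10J$ further stages. Hence all bounds are uniform in $k$.

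We now place the waves in
\[
\C^{14}=\mathsf P_0\oplus\mathsf P_1\oplus\mathsf O\oplus\C\oplus\C,\qquad\mathsf P_0\cong\mathsf P_1\cong\mathsf O\cong\C^4 .
\]
The beam lies in $\mathsf P_k$, with the index taken modulo $2$. The wave $(c,j)$ lies in the $c$-th coordinate of $\mathsf P_{k-1}$ for even $j$, and of $\mathsf O$ for odd $j$. The last two coordinates contain the waves $*$ and the idler. Older generations stay where they are. Since $L$ is odd, $\mathsf P_{k-1}$ is vacated by the end of the stage.

At each point, at most one wave in each coordinate is not negligible. We cut off every wave where it is negligible, and call the sum $\bar w$. Let $w^{(j)}$ be its part belonging to generation $j$. Then $\bar w=0$ for $s\ge S/2$, where $S=\La^{1.1}$, and $\bar w(0,T)=0$ near both ends of the stage. By construction,
\begin{equation}\label{crude}
|\bar w|\le2,\qquad\|\bar w_s\|_{L^2_s}+\|\bar w_T\|_{L^\infty}\le\La^{K+1}.
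\end{equation}
For $k>k_0$ the inflow is small:
\begin{equation}\label{inflow}
\int_{I_8}|\bar w(0,T)|^{p+1}dT\lesssim\beta\La .
\end{equation}
Indeed, $\Pi(\tilde\rho(0))\lesssim\beta$, and $\kappa(T)=1$ outside a set of measure $O(\beta\La)$.

For a generation whose markers are $u_1,u_2$, let $\vartheta_j=\arctan(|u_2|/|u_1|)$. For $j=k-1$ we use this only for $T\notin I_4$.

\begin{lemma}\label{marker}
Where generation $j$ is not negligible, $\vartheta_j$ lies in a fixed central part of $\mathcal I_j$, and
\[
\La^{-2}\le-\partial_s\vartheta_j\le\La^{k-j+1},\qquad|\partial_T\vartheta_j|\le\La^{k-j+1}.
\]
In the strip, $0<\partial_T\vartheta_k\le k^C/\La$ and $\partial_s\vartheta_k+\Omega\in\La^{-1}\Sy$.
\end{lemma}

\begin{proof}
For the beam outside the strip this follows from Lemma \ref{beam}. For slow generations it follows from Proposition \ref{formal}(ii). In the strip, \eqref{amp} gives
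\[
\partial_s\vartheta_k+\mathsf u\,\partial_T\vartheta_k+\Omega\in\e\Sy,\qquad\mathsf u=\xi_0/\omega_0 .
\]
Differentiate in $T$. By \eqref{small}, the integral of $|\mathsf u_T|$ along a ray is small. Also $|\Omega_T|\lesssim k^{-C_2}/(\beta\La)$, while $k^{-C}\le\La\partial_T\vartheta_k\le k^C$ at $s=s_3$. For large $C_2$, independent of $C_3$, the latter bounds persist throughout the strip. The claims follow.
\end{proof}

\subsection{The potential}

\begin{proposition}\label{pot}
There is a smooth $h(u,T)$, supported in $\{k^{-C}\le|u|\le4\}\times I_4$, such that
\[
\e^2\bar w_{sT}+\nabla(G+h)(\bar w)\quad\text{is negligible,}
\]
and
\[
\|h\|_{C^{40}_u}\le\frac{c_*\beta}2,\qquad|h|\le\frac G4,\qquad\int\sup_u\frac{|h_T|}G\,dT\le k^C .
\]
\end{proposition}

\begin{proof}
Let $w_\nu=b_\nu e^{i\phi_\nu/\e}$ and $E_\nu=V-\xi_\nu\omega_\nu$. By \eqref{wkb}, the residual of the wave $\nu$ is
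\[
E_\nu w_\nu+\frac{i\e\sigma_\nu}{2|b_\nu|^2}w_\nu,
\]
with the additional term $-i\e\Omega\omega_0\mathsf Jw_0$ for the beam. We first find a function $H(u,s,T)$ such that $-\nabla_uH(\bar w,s,T)$ equals this residual, up to negligible errors. We write $u_\nu$ for the coordinate of $u$ that contains the wave $\nu$.

The first term is produced by $-\frac12\sum E_\nu|u_\nu|^2$. Here $E_\nu$ is cut off outside the region where the wave $\nu$ is not negligible. For the ladders these cut-offs switch within distance $\iota$ of the times $T_j$. On their support,
\[
E_{c,j}=\frac{V\mathsf d_{c,j}}{\xi_{c,j}+\mathsf d_{c,j}}=O(k^C/L).
\]
Separate the part of $E_0$ in $s\ge s_2$ by a cut-off on $[s_2,s_2+1]$, and call the rest of the sum $H_1$. By \eqref{small} and Proposition \ref{formal}, the coefficients of $H_1$ are $O(k^C\iota)$ in $C^{42}_s$, with $C$ independent of $C_3$. They are supported where $\Omega=k^{-C_2}$.

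The term containing $\Omega$ is produced by $\frac\e2\Omega\omega_0\langle i\mathsf Ju_0,u_0\rangle$. For each reaction we add
\[
-\frac\e2\,\sigma\operatorname{Im}\Big[\frac{u_B\bar u_A}{b_B\bar b_A}\Big(\frac{\langle u_0,b_0\rangle}{|\langle u_0,b_0\rangle|}\Big)^{mn}\Big(\frac{\bar u_Ib_I}{|u_Ib_I|}\Big)^me^{-i\Psi/\e}\Big],
\]
where $\Psi=\phi_B-\phi_A+m(n\phi_0-\phi_I)$. The bracket equals $1$ at $u=\bar w$. Since $\nabla\arg u=iu/|u|^2$, the gradient at $\bar w$ gives exactly the sources \eqref{MR}.

For the ladders we use this formula on each piece, where $m$ is an integer, and cut it off near the ends of the piece. When $m>0$ we also insert cut-offs to $|u_I|\ge\La^{-2}$ and $|\langle u_0,b_0\rangle|\ge k^{-C}$. For the absorber we omit the cut-off in $u_I$ and replace the idler factor by $\bar u_I/\bar b_I$. In all cases the coefficients lie in $\La^C\Sy$. To see this, note that $\Theta'/\sqrt{(\Theta+\fl)(1-\Theta+\fl)}\in\Sy$. For the absorber, $\sigma\le\La^C\min(|b_*|^2,|b_I|^2)$ and $|b_A|\ge\La^{-1}$.

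The choice of the initial phases and Proposition \ref{formal}(iv) show that $\Psi$ is a constant modulo $\e\La^C\Sy$ on each connected part of the support. So $e^{-i\Psi/\e}$ has derivatives of size $\La^C$. Let $H_2$ be the sum of all terms not in $H_1$, and let $H=H_1+H_2$. The derivatives of $H_2$ of order at most $42$ are $O(\e\La^C)$, with $C$ independent of $K$.

It remains to remove the dependence on $s$. By Lemma \ref{marker} we can recover $s$ from the markers. Let $X(u,T)\in[s_1/8,s_3]$ solve
\[
\vartheta_k(X,T)=\arctan(|u_{0,2}|/|u_{0,1}|),
\]
and let it equal the nearer endpoint if there is no solution. Put
\[
c(s,T)=-\int_s^{s_3}(\partial_sH)(\bar w(s',T),s',T)\,ds',\qquad h=\zeta(u)\big[H(u,X,T)-c(X,T)\big].
\]
Here $\zeta$ is a cut-off supported where $|u|\le4$ and $|u_{0,1}|,|u_{0,2}|\ge k^{-C}$. It equals $1$ near $\bar w([0,s_3]\times I_4)$. The integrand in $c$ contains no oscillating factor, because the phases cancel at $u=\bar w$. Near the two endpoints $H=0$ and $c$ does not depend on $s$, so $h$ is smooth. Also $c=0$ near $s_3$. The terms containing $\nabla X$ cancel at $u=\bar w$, and hence $\nabla h(\bar w)=\nabla_uH(\bar w,s,T)$ for all $s\ge0$.

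On the support of $H_1$, Lemma \ref{marker} bounds the $u$-derivatives of $X$ by $k^C$, with $C$ independent of $C_3$. Elsewhere they are $O(\La^C)$. Therefore $\|h\|_{C^{40}}\le k^C\iota+\e\La^C$. We now fix $C_3$ and $K$ large, which gives the first two bounds.

For the third, recall that $G\ge k^{-C}$ on the support of $h$. The leading parts of the coefficients of $H_1$ are stationary at distance greater than $k^C$ from the times $T_j$. So they contribute $k^C$. Their corrections contribute $\La^{-1/4+o(1)}\int dT/\mathsf t=o(1)$. On the support of $H_1$ we have $|X_T|\le k^C/\La$. Finally, $H_2$ contributes $O(\e\La^C)$.
\end{proof}

\section{The feedback}\label{s5}

Put $\mathcal G=G+h$. We want the error $\psi$ to obey the linear equation $\e^2\psi_{sT}=-\mu\psi$, for which the $L^2$ norm does not increase. A gradient does no work around a closed curve. So a wave that is separated from the boundary $s=0$ imposes one constraint on the forces that we can produce. We meet these constraints by adjusting the amplitudes of the generations.

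Let $\delta_1\gg\delta_2\gg\delta_3\gg\delta_4$ be negative powers of $\La$. They are chosen in this order, after $K$ and before $J$. In this section the exponents in $\La^C$ may depend on them, but not on $J$. Choose $j_1$ such that all generations $j\le k-j_1$ together have amplitude at most $\delta_1$. Call the generations $k-j_1\le j\le k$ \emph{active}. For real parameters $\gamma_j$, put $\Gamma=\sum\gamma_jw^{(j)}$, the sum being over the active generations. We consider states with
\begin{equation}\label{boot}
\|\psi\|_{L^2(0,S)}\le\La^{-J},\qquad\|\psi_s\|_{L^2(0,S)}\le\La^{K+2},\qquad|\gamma_j|\le\La^{K+4-J}.
\end{equation}
Then $\|\psi\|_{L^\infty(0,S)}\le\La^{C-J/2}$. The force to be cancelled is
\[
Q=\nabla\mathcal G(\bar w+\Gamma+\psi)-\nabla\mathcal G(\bar w)-\mu\psi+\e^2\Gamma_{sT}.
\]
It depends on the rates $\gamma_j'$.

We divide the stage into three periods: before $I_5$, during $I_5$, and after $I_5$. In the first period $\gamma_k=0$. In the second, all $\gamma_j$ decrease linearly to zero before $I_4$ begins, and then remain zero. In particular $h=0$ whenever $\Gamma\ne0$. The remaining rates are chosen in the next proposition.

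\begin{proposition}\label{feed}
One can choose the remaining rates $\gamma_j'$ and a potential $h_f(u)$, as functions of $(T,\psi,\gamma)$, so that under \eqref{boot} the following hold.
\begin{enumerate}
\item[(i)] $h_f$ is supported in $\{\delta_2^2/2\le|u|\le4\}$, and $\|h_f\|_{C^{40}}\le\La^{C-J}$.
\item[(ii)] $\displaystyle\sup_{s\le S}\Big|\int_0^s\big(Q+\nabla h_f(\bar w+\Gamma+\psi)\big)\Big|\le\La^{-J-2K-20}$.
\item[(iii)] The chosen rates satisfy $|\gamma_j'|\le k^C\La^{-1}|\gamma_j|+\La^{K+1-J}$.
\item[(iv)] Apart from jumps at three times, $h_f\in L^\infty$ is Lipschitz in $(\psi,\gamma)\in L^2\times\R^{j_1+1}$ with constant $\La^C$, and in $T$ with constant $\La^{C-J/3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $p\ge9/5$, Taylor's formula and the equation for $w^{(j)}$ give
\[
Q=Q_*+\sum_jQ_j+O(\La^{C-3J/2}),
\]
where, with $\rho_j=|w^{(j)}|^2$,
\begin{align*}
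Q_*&=\nabla\mathcal G(\bar w+\Gamma+\psi)-\nabla\mathcal G(\bar w+\Gamma)-\mu\psi,\\
Q_j&=\e^2\gamma_j'\,\partial_sw^{(j)}+2\gamma_j\rho_jV'(|\bar w|^2)\,\bar w .
\end{align*}
Let $\chi$ vanish on $[0,1]$ and equal $1$ on $[2,\infty)$, and put
\[
\chi^{j}=\chi(|w^{(j)}|/\delta_1)\prod_{i>j}\big(1-\chi(|w^{(i)}|/\delta_1)\big).
\]
In the first and third periods let $Y_j=\chi^jQ_*+\chi(|w^{(j)}|/\delta_2)Q_j$. In the second period the beam covers all other waves. There we let $Y_k=\chi^kQ_*+\sum_jQ_j$, and $Y_j=0$ for $j<k$.

Where $\sum\chi^j\ne1$, we have $|\bar w|\lesssim\delta_1$ and hence $|Q_*|\lesssim\delta_1^{4/5}|\psi|$. The omitted parts of the $Q_j$ carry a factor $\delta_2^{4/5}$. So for suitable $\delta_1$ and $\delta_2$, the $L^1$ norm of $Q-\sum Y_j$ is much smaller than the bound in (ii).

Let $P_\delta$ be convolution with a mollifier supported in $[\delta,2\delta]$, functions being extended by zero to $s<0$. Put
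\[
Z_j=P_{\delta_3}Y_j,\qquad\tilde w=P_{\delta_4}\bar w .
\]
Then $|\int_0^s(Y_j-Z_j)|\lesssim\delta_3^{1/2}\|Y_j\|_{L^2}$, which is acceptable for small $\delta_3$. By \eqref{crude}, $|\tilde w-\bar w|\lesssim\delta_4^{1/2}\La^{K+1}$ for $s\ge\delta_3/2$.

The markers of generation $j$ are at least $k^{-C}|w^{(j)}|$, and are unimodal up to a factor $k^C$. So they exceed $\delta_2^2$ on the convex hull of $\operatorname{supp}Z_j$. Let $X_j(u)$ be obtained by inverting $P_{\delta_4}\vartheta_j$, as in Proposition \ref{pot}. Let $\zeta_j(u)$ be a cut-off to the set where these markers exceed $\delta_2^2/2$, their angle lies in $\mathcal I_j$, and $|u|\le4$. We take $\zeta_j=1$ near those values of $\bar w$ at which the markers of generation $j$ are at least $\delta_2^2$. The intervals $\mathcal I_j$ are disjoint, so $\zeta_j$ does not see the other generations. Define
\[
c_j(s)=-\int_s^\infty Z_j'\cdot\tilde w,\qquad h_f=\sum_j\zeta_j(u)\big[c_j(X_j(u))-Z_j(X_j(u))\cdot u\big].
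\]
Where $\zeta_j=1$, the gradient of the $j$-th term is
\[
-Z_j(X_j)+\big(Z_j'(X_j)\cdot(\tilde w(X_j)-u)\big)\nabla X_j .
\]
By Lemma \ref{marker}, $|X_j(\bar w(s))-s|\le\delta_4\La^C$, with $C$ independent of $\delta_4$. So for small $\delta_4$ this gradient at $u=\bar w(s)$ equals $-Z_j(s)$ up to an acceptable error. Replacing $\bar w$ by $\bar w+\Gamma+\psi$ costs $\La^{C-3J/2}$.

It remains to check that the derivative of $\zeta_j$ does not contribute. To the right of $\operatorname{supp}Z_j$ the bracket vanishes. To the left it equals the constant $\int Z_j\cdot\tilde w_s\,ds$. For the beam in the first two periods this constant is harmless, since $\zeta_k=1$ all the way to $s=0$. In every other case we choose $\gamma_j'$ so that
\begin{equation}\label{circ}
\int Z_j\cdot\tilde w_s\,ds=0 .
\end{equation}

This is a linear equation for $\gamma_j'$. Different generations lie in orthogonal coordinates or have disjoint supports. So the coefficient of $\gamma_j'$ is $\approx\e^2\|\partial_sw^{(j)}\|_{L^2}^2$. It is at least $k^{-C}\La$, because the markers retain their energy. Up to $o(1)$, the coefficient of $\gamma_j$ is
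\[
\int\rho_jV'\,\partial_s|\bar w|^2\,ds .
\]
This is $O(1)$ for the beam, whose density is unimodal, and $o(1)$ for a slow generation. The remaining term in \eqref{circ} is $O(\La^{K+1}\|\psi\|_{L^2})$. This proves (ii) and (iii).

Parts (i) and (iv) follow from the formulas, because every function of $s$ in $h_f$ has been mollified. For the dependence of $Q_*$ on $T$ we use \eqref{crude} and the fact that $\nabla^2G$ is locally H\"older continuous of order $4/5$.
\end{proof}

\section{Error estimates and the proof of Theorem \ref{main}}\label{s6}

\subsection{The boundary data}
Divide each stage into intervals of length $\Delta\approx\La^{-J_2}$, compatible with the periods of Section \ref{s5}. We define the boundary data on these intervals one after another, in the form
\[
w(0,T)=\bar w(0,T)+\Gamma(0,T)+W(T),
\]
and we put
\[
\psi=w-W-\bar w-\Gamma\qquad(s\ge0).
\]
Thus $\psi(0,T)=0$. Initially $w=\psi=0$ and $\gamma=0$.

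Suppose that the data are defined up to the beginning $T'$ of an interval, and that \eqref{boot} holds at $T'$. By Lemma \ref{goursat} they determine $\psi(\cdot,T')$. Proposition \ref{feed} gives rates $\gamma'$, which we keep constant on the interval, and a potential $h_f$. Put
\[
\mathcal G_f=G+h(\cdot,T')+h_f .
\]
Then $\mathcal G_f\approx G$. Let $W$ be given by Lemma \ref{dust} for $h(\cdot,T')+h_f$ and $\delta=\La^{-J_1}$, rescaled to the interval. At the end of a stage we keep the $\gamma_j$ of those generations that remain active.

We first bound the energy. We have $|\partial_Tw(0,T)|\le\La^C$, with $C$ independent of $\eta$. So by \eqref{far}, stage $k$ contributes at most $\La^CA^2/v\le\La^{-1}$ to $\int|\varphi'|^2dv$. By \eqref{units}, \eqref{inflow} and Lemma \ref{dust}, its contribution to the last term of \eqref{Ebound} is $O(\beta_k)$ if $k>k_0$. For $k=k_0$ it is $1+O(\beta_{k_0})$, because $\Pi(1)=2/(p+1)+O(\beta)$. With Hardy's inequality for the middle term, we obtain
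\begin{equation}\label{Etotal}
E\le|S^{d-1}|\big(1+O(1/k_0)\big).
\end{equation}
The same bound holds if we stop the construction at any point, finish the stage with $W=0$ and constant $\gamma$, and continue by zero. Hence \eqref{flux} is available throughout the construction. In the variables of the stage it reads
\begin{equation}\label{apriori}
\int_{I_8}|w(s,T)|^{p+1}dT\lesssim\La,\qquad\int_0^{\La^{20J}}\e^2|w_s|^2ds\lesssim\La .
\end{equation}

\begin{proposition}\label{closed}
The bounds \eqref{boot} hold at the beginning of every interval. The construction therefore continues through all stages.
\end{proposition}

\begin{proof}
Assume \eqref{boot} at all earlier division points. The bound for $\psi_s$ follows from \eqref{apriori} and \eqref{crude}. The $\gamma_j$ are reset to zero in every stage. So Proposition \ref{feed}(iii) and Gronwall's inequality, applied over at most two stages, give the bound for $\gamma_j$. It remains to estimate $\psi$ in $L^2$.

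The difficulty is that $S$ grows from stage to stage, so the solution enters regions already crossed by earlier oscillations $W$. We therefore estimate $\psi$ beyond $S$ as well. For $S\le X\le\La^{20J}$, put
\[
\mathcal H=\int_0^S\frac\mu2|\psi|^2ds+\int_S^X\mathcal G_f(\psi)\,ds .
\]
Let $B(s)$ be the primitive, with $B(0)=0$, of the function equal to $\mu\psi$ on $[0,S]$ and to $\nabla\mathcal G_f(\psi)$ on $[S,X]$.

\emph{One interval.} By \eqref{apriori}, $|w-W|\le\La^{CJ}$ on $[0,X]$. By \eqref{model}, $w-W$ varies over the interval by at most $\Delta\La^{CJ_1}$. We integrate \eqref{model} in $s$ and $T$, and use Lemma \ref{dust} and Propositions \ref{pot} and \ref{feed}. This gives, uniformly on $[0,X]$,
\begin{equation}\label{step}
\psi(T'+\Delta)=\psi(T')+\Delta\e^{-2}(\mathcal R-B)+O(\Delta\La^{-J_1/2}).
\end{equation}
Here $\mathcal R(s)$ is constant for $s\ge S$, and $|\mathcal R|\le2\La^{-J-2K-20}$. Now
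\[
\int_0^XB_s\cdot(\mathcal R-B)=-\frac12|B(X)|^2+\int_0^S\mu\psi\cdot\mathcal R+\mathcal R(S)\cdot\big(B(X)-B(S)\big).
\]
The right side is at most
\[
CS^{1/2}\|\psi\|_{L^2(0,S)}\|\mathcal R\|_{L^\infty}+\|\mathcal R\|_{L^\infty}^2 .
\]
So, with $\mathcal G_f$ frozen, $\mathcal H$ increases by at most $\Delta\La^{-2J-15}$.

\emph{One stage.} We must also account for the changes of $\mathcal G_f$. By \eqref{step}, over one interval $\psi$ changes by at most $\Delta\La^{C-J}$ in $L^2(0,S)$. By Proposition \ref{feed}(i) and (iv), the variation of $h_f$ over the stage, measured in the norm $\sup|\cdot|/G$, is at most $\La^{C-J/3}\le1$. By Proposition \ref{pot}, that of $h$ is at most $k^C$. Hence, for division points $T'<T''$ of one stage,
\begin{equation}\label{stage}
\mathcal H(T'')\le\exp(k^C)\big(\mathcal H(T')+\La^{-2J-13}\big).
\end{equation}

\emph{Change of stage.} Keep the physical length $\ell X$ fixed, and let $\mathsf g=A_{k+1}/A_k$. By Lemma \ref{base},
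\[
\frac{\mu_{k+1}}2|u/\mathsf g|^2\le G_{k+1}(u/\mathsf g)\lesssim\mathsf g^{-2}G_k(u),\qquad\mu_{k+1}|u/\mathsf g|^2\lesssim\mathsf g^{-2}\mu_k|u|^2 .
\]
So the change of units multiplies $\mathcal H/X$ by at most $C\mathsf g^{-2}$, and $\mathsf g^2=\La^{1+O(K\eta)}$.

At the same moment $\psi$ changes on $[0,S]$, because one generation is discarded and another ceases to be active. The first has amplitude at most $\La^{-4J}$ by \eqref{old}. The second contributes at most $|\gamma_j|\delta_1$. Together with the negligible terms, they add at most $\La^{-2J-13}$ to $2\mathcal H$.

\emph{Conclusion.} To estimate $\psi$ in stage $k$, take the physical length $\ell_kS_k$ and go back to stage $k-10J$. By \eqref{apriori} and Lemma \ref{dust}, that stage contains a time at which
\[
\int_0^X|w|^{p+1}ds\lesssim X\qquad\text{and}\qquad|W|\lesssim1 .
\]
At the preceding division point we have $\mathcal H/X\lesssim1$. By \eqref{stage}, each stage and the subsequent change of units together multiply $\mathcal H/X$ by at most $\La_k^{-0.9}$, apart from the additive errors. Therefore, in stage $k$,
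\[
\frac\mu2\|\psi\|_{L^2(0,S)}^2\le\La^{-8J}+\La^{-2J-5}.
\]
This improves on \eqref{boot}. If $k-10J<k_0$, we start instead from the initial time, at which $\mathcal H=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $u$ be the solution that Lemma \ref{goursat} associates with the boundary data just constructed. Its energy satisfies \eqref{Etotal}.

At the end of stage $k$, the beam $w^{(k)}$ is supported in $[\La^{1/2},S]$, and no other part of $\bar w$ is present there. Pair $w_s$ with $\partial_sw^{(k)}$, and integrate the term containing $\psi$ by parts. By \eqref{boot} and the Cauchy--Schwarz inequality,
\[
\int_{\La^{1/2}}^S\e^2|w_s|^2ds\ge(1-o(1))\int\e^2|\partial_sw^{(k)}|^2ds .
\]
By \eqref{units} and \eqref{Ek}, this means that
\[
\int_{\ell_k\La_k^{1/2}}^{\ell_kS_k}|\sw_y(y,v_k')|^2dy\ge(1-o(1))\,\mathcal E_{k+1},
\]
where $v_k'$ is the advanced time at which the stage ends.

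On the slice $t=t_k=v'_k/2$, the point with retarded time $y$ has advanced time $v_k'-y$. By \eqref{far} and \eqref{model}, the same inequality holds on this slice. The bound \eqref{far} also shows that the integral of $r^{-2}|\sw|^2$ over this part of the slice tends to zero. Finally,
\[
\sw_y=\frac12r^{(d-1)/2}(u_t-u_r)-\frac{d-1}{4r}\sw .
\]
It follows that
\[
\liminf_{k\to\infty}\ \frac12\int_{|x|<t_k-\ell_k}\big(|\nabla u|^2+|u_t|^2\big)(x,t_k)\,dx\ge|S^{d-1}|\big(1-O(1/k_0)\big).
\]
Since $\ell_k\to\infty$, comparison with \eqref{Etotal} gives \eqref{ret} when $k_0$ is large.

The rescaling $u\mapsto\varkappa^{-2/(p-1)}u(x/\varkappa,t/\varkappa)$ preserves both \eqref{nlw} and \eqref{ret}. It multiplies the energy by $\varkappa^{d-2-4/(p-1)}$, and this exponent is negative. Taking $\varkappa$ large gives $E<\delta$, which completes the proof. \qed

\end{document}
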